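\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumptions}[theorem]{Assumptions}
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\bn}{\mathbf n}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\intO}{\int_\Omega}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Tumour division in a Cahn-Hilliard-Brinkman model with chemotaxis, and finite-time singularities of the Mullins-Sekerka flow}
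\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tumours are described by phase fields largely because they are expected to change their topology. We prove that this happens in the Cahn-Hilliard-Brinkman model with chemotaxis. In three dimensions, a tumour whose lobes are joined by necks of radius $r$ divides before time $Cr^3|\log r|$. This holds without symmetry, for every solution satisfying the energy inequality, and uniformly in the interface thickness down to the sharp interface model. We also show that the sharp interface model breaks down in the plane. In particular, the two-sided Mullins-Sekerka flow develops singularities from embedded spheres and from Jordan curves. Finally, in the absence of nutrient and sources, every axisymmetric periodic cord with less area than the cylinder of equal volume becomes singular in finite time. This includes arbitrarily small perturbations of a cylinder beyond Plateau's threshold.
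\end{abstract}

\noindent{\bf AMS-Classification:} 35K35, 35Q92, 35R35, 35B44, 53E10, 92C50

\section{Introduction}
Continuum models represent the boundary of a tumour either by a moving surface \cite{Greenspan,Friedman} or by the transition layer of a phase field \cite{WLFC,GLSS}. The standard argument for the second choice is that tumours split and merge, and that a classical solution of a free boundary problem cannot follow them through such events, see \cite{CLN,EGN}. This argument has rested on numerical evidence. We prove that splitting and breakdown do occur in the model of Ebenbeck and Garcke \cite{EG}.

In a bounded domain $\Omega\subset\R^d$, $d=2,3$, with outer normal $\bn$, the model reads
\begin{subequations}\label{CHB}
\begin{align}
\div\bv&=\Gamma_\bv(\vp,\sigma),\label{CHBa}\\
-\div\mathbf T+\nu\bv&=\mu\na\vp+\omega\na\sigma,\label{CHBb}\\
\pa_t\vp+\div(\vp\bv)&=\div(m(\vp)\na\mu)+\Gamma_\vp(\vp,\sigma,\mu),\label{CHBc}\\
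\mu&=\ep^{-1}\psi'(\vp)-\ep\Delta\vp-\chi_\vp\sigma,\label{CHBd}\\
\pa_t\sigma+\div(\sigma\bv)&=\div(n(\vp)\na\omega)-\Gamma_\sigma(\vp,\sigma,\mu),\label{CHBe}
\end{align}
\end{subequations}
where
\[
\mathbf T=2\eta(\vp)D\bv+\lambda(\vp)(\div\bv)\mathbf I-p\mathbf I,\qquad
\omega=\chi_\sigma\sigma+\chi_\vp(1-\vp),
\]
and $D\bv$ is the symmetric gradient. The phase field $\vp$ is close to $1$ in the tumour and to $-1$ in healthy tissue. Moreover, $\sigma$ is the nutrient, $\mu$ and $\omega$ are the chemical potentials of $\vp$ and $\sigma$, and $\bv$ and $p$ are the velocity and the pressure. On $\pa\Omega$ one requires
\begin{equation}\label{BC}
\pa_\bn\vp=\pa_\bn\mu=0,\qquad n(\vp)\pa_\bn\omega=b(\sigma_\infty-\sigma),\qquad \mathbf T\bn=\mathbf 0 .
\end{equation}
Because of active transport, $\sigma$ need not be bounded in $H^1$ as $\ep\to0$. We therefore write \eqref{CHBd} as
\begin{equation}\label{weq}
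\ep^{-1}\psi'(\vp)-\ep\Delta\vp=w+\beta\vp,\qquad
w:=\mu+\frac{\chi_\vp}{\chi_\sigma}\,\omega-\beta,\qquad \beta:=\frac{\chi_\vp^2}{\chi_\sigma}.
\end{equation}

We regard the sharp interface model as the case $\ep=0$, compare the formal asymptotics in \cite{GLSS,EGN}. Here $\vp=\pm1$ on the two sides of a hypersurface $\Sigma(t)$. The equations \eqref{CHBa}--\eqref{CHBc} and \eqref{CHBe} hold in each phase, \eqref{BC} is kept, and on $\Sigma(t)$
\begin{equation}\label{sharp}
\begin{gathered}
[\bv]=\mathbf 0,\qquad[\mu]=[\omega]=0,\qquad \gamma\kappa=2w,\qquad
[\mathbf T]\bn_\Sigma=-(2\mu+[\sigma]\omega)\bn_\Sigma,\\
2(\math{\mathcal V}-\bv\cdot\bn_\Sigma)=-[m\na\mu]\cdot\bn_\Sigma,\qquad
[\sigma](\mathcal V-\bv\cdot\bn_\Sigma)=-[n\na\omega]\cdot\bn_\Sigma .
\end{gathered}
\end{equation}
The normal $\bn_\Sigma$ points out of the tumour, $\mathcal V$ is the normal velocity, and $\kappa$ is the sum of the principal curvatures, positive for balls. The bracket is the tumour value minus the healthy value, and $\gamma=\int_{-1}^1\sqrt{2\psi}$. Without flow, nutrient and sources, one obtains the two-sided Mullins-Sekerka flow
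\begin{equation}\label{MS}
\Delta\mu=0\ \text{ in }\Omega\setminus\Sigma,\qquad
2\mu=\gamma\kappa,\quad 2\mathcal V=-[m\na\mu]\cdot\bn_\Sigma\ \text{ on }\Sigma,\qquad
\pa_\bn\mu=0\ \text{ on }\pa\Omega .
\end{equation}

\subsection{Modelling aspects and comparison with other results}
\begin{enumerate}[$\bullet$]
\item Global weak solutions of \eqref{CHB} were constructed in \cite{EG} for fixed $\ep$. The Cahn-Hilliard equation converges to \eqref{MS} as long as the latter has a smooth solution \cite{ABC}, and to a varifold solution for all times \cite{Chen}. Sharp interface limits of tumour models are studied in \cite{MR,Lam,RR}. These results do not say whether a connected tumour ever divides.

\item Problem \eqref{MS} has unique local classical solutions \cite{CHY,ES}, and it does not preserve convexity \cite{Mayer}. Singularities are known for disconnected interfaces, where a component may disappear, see \cite{Stoth} for the radial case. We are not aware of an earlier proof of a singularity starting from a connected interface. For mean curvature flow, dumbbells pinch off, whereas embedded plane curves do not \cite{Grayson1,Grayson2}. The maximum principle behind these facts is not available here. For surface diffusion we refer to \cite{GI,Wheeler}.

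\item The mechanism in three dimensions is evaporation. Heuristically, a tube of radius $r$ has chemical potential of order $1/r$ and capacity of order $1/|\log r|$ per unit length. It therefore dissipates energy at the rate $r^{-2}|\log r|^{-1}$, although it stores only an energy of order $r$. Proposition \ref{neck} turns this rate into a lower bound for every connection of small energy, whatever its shape. The Brinkman flow cannot prevent the division, since it only adds to the dissipation.

\item In the plane a thin straight neck has no curvature, and its energy is not small. We use instead that the concave ends of the neck draw mass out of it at a rate which does not decrease with its width.

\item Several of our tools come from earlier work. The monotonicity formula for mean curvature given by an ambient Sobolev function is due to Sch\"atzle \cite{Schaetzle}, with diffuse versions in \cite{Tonegawa,RT}. Discrepancy estimates go back to Modica \cite{Modica}, see also \cite{Chen,RS}. We prove a short variant which is quantitative in $\ep$. The mean value of $w$ is estimated as in \cite{Chen}, calibrations are used as in \cite{FLS}, and density bounds are added along a connected set in the spirit of \cite{Topping}. For surfaces of revolution we use the complex variable of Kenmotsu \cite{Kenmotsu}.
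\end{enumerate}

\subsection{Notation and preliminaries}
Function spaces refer to $\Omega$ unless another set is indicated. We write $|\cdot|$ for volume, area or length, $B_s$ for a ball of radius $s$, and $f_+=\max(f,0)$. For a set $G$ we put $\vp_G=2\cdot\mathbf 1_G-1$. The interfacial energy is the measure
\[
e=\Big(\frac\ep2|\na\vp|^2+\frac1\ep\psi(\vp)\Big)dx\quad\text{if }\ep>0,\qquad
e=\gamma\,\mathcal H^{d-1}|_{\Sigma}\quad\text{if }\ep=0,
\]
where $\Sigma$ is the reduced boundary of $\{\vp=1\}$ in $\Omega$. We write $e_t$ for this measure at time $t$. The total energy of \cite{EG} is
\[
E=e(\Omega)+\frac1{2\chi_\sigma}\norm{\omega}_{L^2}^2-\frac\beta2\norm{1-\vp}_{L^2}^2 .
\]
Let $X\in C^1_c(\Omega;\R^d)$. Multiplying \eqref{weq} by $X\cdot\na\vp$ gives
\begin{equation}\label{FV}
\intO\div X\,de-\ep\intO\na\vp\otimes\na\vp:\na X=\intO\vp\div(wX)+\frac\beta2\vp^2\div X .
\end{equation}
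Its counterpart for $\ep=0$ is the weak form of $\gamma\kappa=2w$,
\begin{equation}\label{FV0}
\intO(\mathbf I-\bn_\Sigma\otimes\bn_\Sigma):\na X\,de=\intO\vp\div(wX).
\end{equation}
We shall use the following trace theorem of Meyers and Ziemer.

\begin{lemma}[{\cite[Thm.~5.12.4]{Ziemer}}]\label{MZ}
If a Radon measure $\mathfrak m$ on $\R^d$ satisfies $\mathfrak m(B_s)\le Ms^{d-1}$ for all balls, then $\int|f|\,d\mathfrak m\le C(d)M\int_{\R^d}|\na f|$ for all $f\in C^1_c(\R^d)$.
\end{lemma}

\section{Main results}
\begin{assumptions}\label{ass}
The boundary $\pa\Omega$ is of class $C^{1,1}$, and the following data do not depend on $\ep$.
\begin{enumerate}
\item[(A1)] We have $\chi_\sigma,\nu>0$, $\chi_\vp,b\ge0$ and $\sigma_\infty\in L^\infty(0,\infty;L^2(\pa\Omega))$.
\item[(A2)] The functions $m,n,\eta,\lambda$ are continuous and bounded, $m,n,\eta$ have positive lower bounds, and $\lambda\ge0$. The viscosities $\eta,\lambda$ are $C^2$ with bounded first derivatives.
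\item[(A3)] The function $\Gamma_\bv\in C^1(\R^2)$ is bounded. For $i\in\{\vp,\sigma\}$ we have $\Gamma_i=\Lambda_i(\vp,\sigma)-\theta_i(\vp,\sigma)\mu$, where $\Lambda_i$ is continuous with linear growth, $\theta_i$ is continuous and bounded, and $\theta_\vp\ge0$.
\item[(A4)] The potential is $\psi=\frac12g^2$. Here $g\in C^2(\R)$ is concave, $g(\pm1)=0$, $g''$ is bounded, and $g''<0$ on $[-1,1]$.
\end{enumerate}
\end{assumptions}
Condition (A4) covers $\psi(s)=\frac14(1-s^2)^2$ and modifications of it with quadratic growth. It implies
\begin{equation}\label{gprop}
\psi(s)\ge c(|s|-1)^2,\qquad|\psi'(s)|\le C(1+|s|^3),\qquad (g')^2+|g''|g_+\ge c\big(1+(g')^2\big).
\end{equation}
For the last inequality, note that $g'$ vanishes at a single point, at which $|g''|g>0$, and that $|g'|$ is bounded below outside $(-1,1)$.

Let $\bu$ be the gradient of the Newtonian potential of $\Gamma_\bv\mathbf 1_\Omega$, so that $\div\bu=\Gamma_\bv$ in $\Omega$ and $\norm{\bu}_{L^\infty}+\norm{\bu}_{H^1}\le C$. We set
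\begin{align*}
\mathcal D&=\intO m|\na\mu|^2+n|\na\omega|^2+2\eta|D\bv|^2+\nu|\bv|^2,\\
\mathcal R&=\intO\Gamma_\vp\mu-\Gamma_\sigma\omega+\bu\cdot(\vp\na\mu+\sigma\na\omega)+2\eta D\bv:\na\bu+\nu\bv\cdot\bu\\
&\quad+\int_{\pa\Omega}b(\sigma_\infty-\sigma)\omega-(\vp\mu+\sigma\omega)\,\bu\cdot\bn .
\end{align*}

\begin{definition}[Dissipative solution]\label{def}
Let $\ep\ge0$. A quadruple $(\vp,\sigma,\mu,\bv)$ is a dissipative solution on $[0,T]$ if $\vp,\sigma$ are weakly continuous with values in $L^2$, if $\mu,\omega,\bv\in L^2(0,T;H^1)$ and $\div\bv=\Gamma_\bv$, if $e_t(\Omega)$ is essentially bounded, and if the following hold.
\begin{enumerate}[(i)]
\item For all $\zeta\in W^{1,3}\cap C(\overline\Omega)$, in the sense of distributions on $(0,T)$,
\begin{align}
\frac d{dt}\intO\vp\zeta&=\intO(\vp\bv-m\na\mu)\cdot\na\zeta+\Gamma_\vp\zeta-\int_{\pa\Omega}\vp\zeta\,\bv\cdot\bn,\label{weakphi}\\
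\frac d{dt}\intO\sigma\zeta&=\intO(\sigma\bv-n\na\omega)\cdot\na\zeta-\Gamma_\sigma\zeta+\int_{\pa\Omega}\big(b(\sigma_\infty-\sigma)-\sigma\bv\cdot\bn\big)\zeta .\label{weaksigma}
\end{align}
\item For a.e.\ $t$, either $\ep>0$, $\vp(t)\in H^2$ and \eqref{weq} holds, or $\ep=0$, $\vp(t)\in BV(\Omega;\{\pm1\})$ and \eqref{FV0} holds.
\item For a.e.\ $t$,
\begin{equation}\label{EI}
E(t)+\int_0^t\mathcal D\le E(0)+\int_0^t\mathcal R .
\end{equation}
\end{enumerate}
The initial values are denoted by $\vp_0,\sigma_0,\omega_0$.
\end{definition}
By a classical solution for $\ep=0$ we mean a smooth family of closed embedded hypersurfaces in $\Omega$, with fields that solve the sharp interface model and are smooth up to the boundary of each phase. Section \ref{secEI} shows that classical solutions, as well as the weak solutions constructed in \cite{EG}, are dissipative. The momentum balance enters Definition \ref{def} only through \eqref{EI}. Hence the models without flow are included, in particular the Cahn-Hilliard equation and \eqref{MS}.

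Let $d=3$ and $G=G_1\cup\dots\cup G_k$ with $k\ge2$. The lobes $G_i$ are smooth domains with connected boundaries and pairwise disjoint closures contained in $\Omega$. Fix $\delta\in(0,1)$ such that $\pa G$ has a tubular neighbourhood of radius $4\delta$ in $\Omega$, and put
\[
S_i(s)=\{x:\dist(x,G_i)=s\},\qquad A=\{x:\delta<\dist(x,G)<3\delta\}.
\]
We call $\vp$ \emph{divided} if, for every $i$, we have $\vp>\frac12$ on at least half of the volume of $G_i$, and $\vp<-\frac12$ in a neighbourhood of some closed surface $S_i(s)$ with $s\in(\delta,3\delta)$. The tumour $\{\vp>0\}$ then has at least $k$ components.

\begin{theorem}[Division in three dimensions]\label{thm3}
Let Assumptions \ref{ass} hold and let $K\ge1$. There are $C,r_0,t_0>0$ with the following property. Let $0<r\le r_0$ and $0\le\ep\le r^2$, and consider a dissipative solution on $[0,T]$ with
\begin{equation}\label{data}
e_0(\Omega)\le\gamma|\pa G|+Kr,\qquad\norm{\vp_0-\vp_G}_{L^1}\le Kr,\qquad\norm{\omega_0}_{BV\cap L^\infty}\le K .
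\end{equation}
For $t\le\min(T,t_0)$, the times in $(0,t)$ at which $\vp$ is not divided lie in a set of measure at most
\[
Ca^3|\log a|,\qquad a:=r+t^{3/7}.
\]
In particular, if $T\ge9Cr^3|\log r|$, the tumour divides before time $9Cr^3|\log r|$.
\end{theorem}

\begin{remark}\label{example}
Join the lobes by tubes of radius $r$ along fixed arcs, and round the junctions at scale $r$. This gives a connected smooth domain $G^r$ with $|\pa G^r|\le|\pa G|+Cr$ and principal curvatures bounded by $C/r$. Let $d_r$ be the signed distance to $\pa G^r$, positive inside, and let $q'=g(q)$, $q(0)=0$. For $\vp_0=q(d_r/\ep)$ the coarea formula gives $e_0(\Omega)\le\gamma|\pa G^r|(1+C\ep/r)$. Thus $\{\vp_0>0\}=G^r$ is connected, and \eqref{data} holds for any fixed smooth $\sigma_0$, with $K$ independent of $r$ and $\ep\le r^2$. For $\ep=0$ take $\vp_0=\vp_{G^r}$.
\end{remark}

For $d=2$ we write points as $(x,y)$. Let $l>0$, and let $h\ge0$ be a continuous even function on $[-3l,3l]$ which vanishes exactly on $[-l,l]$ and at $\pm3l$, with
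\[
h(x)=(|x|-l)^{11/4}\qquad\text{for }l\le|x|\le2l .
\]
Put $G=\{|y|<h(x)\}$, $J=[-l,l]\times\{0\}$ and $L_*=|\pa G|+4l$. We assume that $\overline G\cup J\subset\Omega$ and that $\pa G$ is smooth away from the cusps $(\pm l,0)$.

\begin{theorem}[Breakdown in the plane]\label{thm2}
Let Assumptions \ref{ass} hold and let $K\ge1$. There are $C,r_0>0$ with the following property. Let $0<r\le r_0$, and consider a dissipative solution on $[0,T]$ with $\ep=0$ and
\[
|\Sigma(0)|\le L_*+Kr,\qquad\norm{\vp_0-\vp_G}_{L^1}\le Kr,\qquad\norm{\omega_0}_{W^{1,\infty}}\le K .
\]
If for a.e.\ $t$ the tumour is the interior of a $C^2$ Jordan curve $\Sigma(t)\subset\Omega$, then $T\le Cr$. Moreover, $\dist(\Sigma(t),\pa\Omega)\ge1/C$ for a.e.\ $t$.
\end{theorem}
Smooth Jordan curves satisfying these conditions are obtained by thickening $J$ to a neck of width $r$. A smooth family of embedded hypersurfaces keeps the tumour connected. The two theorems therefore have the following consequence.

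\begin{corollary}\label{cor}
For $d=2$ and $d=3$ there are nonempty $C^1$-open sets of smooth embedded spheres for which the classical solution of the Mullins-Sekerka flow \eqref{MS} has a finite maximal time of existence. For dumbbells with neck radius $r$ as above, this time is $O(r)$ if $d=2$ and $O(r^3|\log r|)$ if $d=3$.
\end{corollary}

A thin initial neck is not necessary. For the last result let $\Omega=\{(x',z)\in\R^2\times(\R/L\mathbb Z):|x'|<R\}$. We consider the sharp interface model without nutrient and sources, with or without the Brinkman flow.

\begin{theorem}[Plateau's criterion]\label{thmP}
Let $\Sigma(0)=\{|x'|=h_0(z)\}$, with $h_0$ smooth and positive, enclose the volume $V$. Assume $\pi R^2>V/L+|\Sigma(0)|$ and
\begin{equation}\label{plateau}
|\Sigma(0)|<2\sqrt{\pi VL}.
\end{equation}
Then every axisymmetric classical solution has a finite time of existence, and its interface stays at a fixed positive distance from $\pa\Omega$.
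\end{theorem}
For \eqref{MS}, axisymmetry is preserved by uniqueness. The right hand side of \eqref{plateau} is the area of the cylinder of volume $V$. For $h_0=\rho(1+\alpha\cos(2\pi z/L))$, the left side minus the right side equals $\frac\pi2\rho L\alpha^2\big((2\pi\rho/L)^2-1\big)+O(\alpha^3)$. So \eqref{plateau} holds for all small $\alpha\ne0$ if $L>2\pi\rho$.

\begin{remark}
\begin{enumerate}[(i)]
\item Theorem \ref{thm3} allows the interface to meet $\pa\Omega$. Its proof also applies on a flat torus with $\Gamma_\bv=0$ and $\bu=\mathbf 0$, if $\overline{G\cup A}$ lies inside one period cell. One only has to omit the boundary integrals. Thus the breakdown does not depend on the presence of a wall.
\item We do not determine the shape of the interface at the singular time. Theorems \ref{thm2} and \ref{thmP} concern $\ep=0$ only. We also do not prove local existence for the fully coupled problem \eqref{sharp}. The theorems apply to any solution which exists.
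\end{enumerate}
\end{remark}

\section{The energy inequality}\label{secEI}
Suppose that $g$ is affine on each side of a bounded interval, or that $\theta_\vp$ has a positive lower bound. For small $\ep>0$ and $(\vp_0,\sigma_0)\in H^1\times L^2$, \cite[Thm.~2.3]{EG} then gives a weak solution of \eqref{CHB}, \eqref{BC} on any interval $[0,T]$. It satisfies $\vp\in L^\infty(H^1)\cap L^2(H^2)$ and $\sigma\in L^\infty(L^2)\cap L^2(H^1)$. It is a limit of Galerkin solutions such that $(\sigma_j,\mu_j,\bv_j)$ converges weakly in $L^2(H^1)$, and $(\vp_j,\sigma_j)$ converges strongly in $L^2(H^1)\times L^2(L^2)$ and almost everywhere.

\begin{lemma}
These weak solutions are dissipative, and so are classical solutions for $\ep=0$.
\end{lemma}
\begin{proof}
Only \eqref{EI} needs an argument. The Galerkin solutions satisfy \eqref{EI} with equality. This is identity (4.4) of \cite{EG} after an integration by parts. Its derivation uses only $\div\bu_j=\Gamma_\bv(\vp_j,\sigma_j)$, so our choice of $\bu_j$ is allowed. The fields $\bu_j$ are uniformly bounded and converge in $L^q(0,T;W^{1,q})$ for all finite $q$. By interpolation, the traces of $\vp_j$ and $\sigma_j$ converge strongly in $L^2(L^2(\pa\Omega))$. Hence each term of $\mathcal R$ other than $-\theta_\vp\mu_j^2$ is the product of a strongly and a weakly convergent factor. The integrals of $\theta_\vp\mu_j^2$ and $\mathcal D$ are lower semicontinuous. The energy converges at $t=0$ and, along a subsequence, for a.e.\ $t$. This proves \eqref{EI}.

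For a classical solution, \eqref{sharp} says that \eqref{CHBb}, \eqref{CHBc} and \eqref{CHBe} hold as identities between measures in $\Omega$. Since $(1-\vp)^2=2(1-\vp)$ and $\frac d{dt}\gamma|\Sigma|=\langle\pa_t\vp,w\rangle$, we have $\frac d{dt}E=\langle\pa_t\vp,\mu\rangle+\langle\pa_t\sigma,\omega\rangle$. Testing the three equations with $\bv-\bu$, $\mu$ and $\omega$ gives $\frac d{dt}E+\mathcal D=\mathcal R$.
\end{proof}

\section{A priori estimates}
In this section we consider a solution as in Theorem \ref{thm3} or Theorem \ref{thm2}. Constants depend on $G$, $K$ and the data in Assumptions \ref{ass}, but not on $r$, $\ep$ or the solution. We decrease $r_0$ and $t_0$ when necessary, and we set
\[
F=1+e(\Omega)+\norm{\omega}_{L^2}^2,\qquad
Y=1+\norm{\mu}_{H^1}+\norm{\omega}_{H^1}+\norm{\bv}_{H^1},\qquad I(t)=\int_0^tY^2 .
\]

\subsection{Estimation of the total energy}
By \eqref{gprop} we have $\norm{|\vp|-1}_{L^2}^2\le C\ep F$. Since $|g(\vp)||\na\vp|\le e$ for $\ep>0$, the function $(|\vp|-1)_+^2$ is bounded by $CF$ in $W^{1,1}$, and hence in $L^1(\pa\Omega)$. We also have $\norm{\omega}_{L^2(\pa\Omega)}^2\le C\norm{\omega}_{L^2}\norm{\omega}_{H^1}$. Therefore
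\begin{equation}\label{basic}
\norm{\vp}_{L^2}^2+\norm{\sigma}_{L^2}^2+\norm{\vp}_{L^2(\pa\Omega)}^2\le CF,\qquad
\norm{\sigma}_{L^2(\pa\Omega)}^2+\norm{\omega}_{L^2(\pa\Omega)}^2\le CFY .
\end{equation}
As $\ep$ is small, we get $cF-C\le E\le CF$. Using \eqref{basic}, the bounds on $\bu$ and $\theta_\vp\ge0$, we obtain
\begin{equation}\label{R}
\mathcal R\le CFY .
\end{equation}

To control the mean value of $w$, fix $X_0\in C_c^\infty(\Omega;\R^d)$ with $X_0(x)=x$ near $\overline G$. Then $\intO\vp_G\div X_0=2d|G|$, so $\intO\vp_0\div X_0\ge3|G|$. Let $[0,t_1]$ be the largest interval on which $\intO\vp\div X_0\ge|G|$. We insert $X_0$ into \eqref{FV} or \eqref{FV0}, split off the mean value $w_\Omega$, and apply Poincar\'e's inequality. On $(0,t_1)$ this gives
\[
|w_\Omega|\le CF+CF^{1/2}\norm{\na w}_{L^2}.
\]
With Korn's inequality it follows that $Y\le CF(1+\mathcal D^{1/2})$. By \eqref{R} we get $\mathcal R\le\frac12\mathcal D+CF^4$, and \eqref{EI} yields $F(t)\le C+C\int_0^tF^4$. Thus, for a.e.\ $t\le\min(t_0,t_1)$,
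\begin{equation}\label{E1}
F(t)\le C,\qquad E(t)+cI(t)\le E(0)+Ct,\qquad I(t)\le C .
\end{equation}

\subsection{Estimation of the time derivatives}
By \eqref{basic}, \eqref{E1} and $H^1\subset L^6$, the right hand sides of \eqref{weakphi} and \eqref{weaksigma} are bounded by
\[
C\norm{\na\zeta}_{L^3}Y+C\norm{\zeta}_{L^\infty}Y^{3/2}.
\]
Put $\Delta_\zeta(t)=|\intO(\vp(t)-\vp_0)\zeta|+|\intO(\omega(t)-\omega_0)\zeta|$. H\"older's and Young's inequalities give, for every $\tau>0$,
\begin{equation}\label{time}
\Delta_\zeta(t)\le C_\zeta\,t^{1/4},\qquad
\Delta_\zeta(t)\le\tau I(t)+C_\tau t\big(\norm{\na\zeta}_{L^3}^2+\norm{\zeta}_{L^\infty}^4\big).
\end{equation}
The first estimate with $\zeta=\div X_0$ shows that $t_1\ge\min(T,t_0)$ if $t_0$ is small. So \eqref{E1} and \eqref{time} hold up to time $\min(T,t_0)$.

Next, $|\vp-\vp_G|\le(\vp_G-\vp)\vp_G+2(|\vp|-1)_+$. We approximate the last factor $\vp_G$ in $L^2$ by a smooth function and use \eqref{time}. This shows that
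\begin{equation}\label{L1}
\norm{\vp(t)-\vp_G}_{L^1}\to0\qquad\text{as }(r,t)\to0,
\end{equation}
uniformly over all solutions under consideration.

\subsection{Estimation of the nutrient energy}
Let $\tilde\omega$ be a Lipschitz function with $\norm{\tilde\omega}_{L^\infty}\le C$. From $\norm{\omega(t)-\tilde\omega}_{L^2}^2\ge0$ we obtain
\[
\norm{\omega(t)}_{L^2}^2\ge\norm{\omega_0}_{L^2}^2-\norm{\omega_0-\tilde\omega}_{L^2}^2-2\Delta_{\tilde\omega}(t).
\]
Moreover, $(1-\vp)^2=2(1-\vp)+\vp^2-1$ and $\norm{\vp^2-1}_{L^1}\le C\sqrt\ep\le Cr$. Hence
\[
\norm{1-\vp(t)}_{L^2}^2\le\norm{1-\vp_0}_{L^2}^2+Cr+2\Delta_1(t).
\]
We insert both inequalities into \eqref{E1} and use \eqref{time} with small $\tau$. The result is
\begin{equation}\label{E2}
e_t(\Omega)+cI(t)\le e_0(\Omega)+C\big(r+t+\norm{\omega_0-\tilde\omega}_{L^2}^2+t\norm{\na\tilde\omega}_{L^3}^2\big)\qquad\text{for a.e.\ }t .
\end{equation}

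\subsection{Estimation of the energy in the necks}
We now assume the hypotheses of Theorem \ref{thm3}. Extend $\omega_0$ in $BV\cap L^\infty$ and let $\tilde\omega$ be its mollification at scale $\ell$. Then $\norm{\omega_0-\tilde\omega}_{L^2}^2\le C\ell$, $\norm{\na\tilde\omega}_{L^1}\le C$ and $\norm{\na\tilde\omega}_{L^\infty}\le C/\ell$. It follows that $\norm{\na\tilde\omega}_{L^3}^2\le C\ell^{-4/3}$. With $\ell=t^{3/7}$, \eqref{E2} becomes
\begin{equation}\label{E3}
e_t(\Omega)+cI(t)\le\gamma|\pa G|+C(r+t^{3/7}).
\end{equation}

Almost all of this energy is needed for the lobes. Let $\xi$ be a smooth extension of the outer normal of $\pa G$ with $|\xi|\le1$, supported within distance $\delta$ of $\pa G$. Put $\Phi(s)=\int_{-1}^sg_+$. Then $|\na\Phi(\vp)|\le e$ and $|\Phi(s)-\frac\gamma2(1+s)|\le C||s|-1|$. Since $\frac12\intO(1+\vp_G)\div\xi=|\pa G|$, we find
\[
e_t(\Omega\setminus A)\ge\intO\Phi(\vp(t))\div\xi\ge\gamma|\pa G|-Cr-\frac\gamma2\Delta_{\div\xi}(t).
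\]
We subtract this from \eqref{E3} and use \eqref{time} once more to obtain
\begin{equation}\label{E4}
e_t(A)+I(t)\le C(r+t^{3/7})\qquad\text{for a.e.\ }t\le\min(T,t_0).
\end{equation}

\section{Estimates for a thin neck}
In Subsections \ref{s1}--\ref{s4} the time is fixed. We only assume that $w\in H^1$ and that $(\vp,w)$ is as in Definition \ref{def}(ii). An \emph{interface point} is a point where $|\vp|\le\frac12$ if $\ep>0$, and a point of $\overline\Sigma\cap\Omega$ if $\ep=0$.

\subsection{The monotonicity formula}\label{s1}
Fix a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ on $[0,\frac12]$ and $\vartheta=0$ on $[1,\infty)$. For balls $\overline{B_s}\subset\Omega$ with a common centre, which we take as the origin, put
\[
\theta(s)=s^{1-d}\int\vartheta(|x|/s)\,de .
\]
The discrepancy is $\Xi=\frac\ep2|\na\vp|^2-\frac1\ep\psi(\vp)$ for $\ep>0$, and $\Xi=0$ for $\ep=0$. Take $X=\vartheta(|x|/s)x$. Since $\vartheta'\le0$, the left hand side of \eqref{FV} or \eqref{FV0} is at least
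\[
\int\Big((d-1)\vartheta+\frac{|x|}s\vartheta'\Big)de-\int\vartheta\,\Xi=-s^d\theta'(s)-\int\vartheta\,\Xi .
\]
Consequently
\begin{equation}\label{mono}
s^d\theta'(s)\ge-\int_{B_s}\Xi_+-C\int_{B_s}\Big(|\vp|(|w|+s|\na w|)+\vp^2\Big).
\end{equation}
As in \cite{Schaetzle}, this gives a uniform trace inequality.

\begin{lemma}\label{trace}
Let $\ep=0$ and $d\in\{2,3\}$. Suppose that $\Sigma$ is a closed $C^2$ hypersurface with $\dist(\Sigma,\pa\Omega)\ge1/M$ and $|\Sigma|+\norm{w}_{H^1}\le M$. Then
\[
\norm{f}_{L^2(\Sigma)}^2\le C_M\norm{f}_{L^2}\norm{f}_{H^1}\qquad\text{for all }f\in H^1 .
\]
\end{lemma}
\begin{proof}
By \eqref{mono} and $H^1\subset L^6$ we have $\theta'(s)\ge-C_Ms^{-1/2}$ for balls centred on $\Sigma$ with $s\le1/(2M)$. Integrating up to $1/(2M)$ bounds $\theta$. Hence $|\Sigma\cap B_s|\le C_Ms^{d-1}$ for all balls. For smooth $f$, apply Lemma \ref{MZ} to $f^2$ times a cut-off function. The general case follows by density.
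\end{proof}

\subsection{Estimation of the discrepancy}
\begin{lemma}\label{disc}
Let $\ep>0$, $\overline{B_{2s}}\subset\Omega$ and $f=w+\beta\vp$. Then
\[
\int_{B_s}\Xi_+\le C\big(\ep\,e(B_s)\big)^{1/2}\Big(\frac{\ep}{s^2}\,e(B_{2s})+\int_{B_{2s}}f^2+\ep^2|\na f|^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
We have $\ep^2\Delta\vp=gg'-\ep f$, where $g$ and its derivatives are evaluated at $\vp$. In particular $\vp\in H^3_{\rm loc}$. Put $P=\ep|\na\vp|$ and $Q=P-g$. Kato's inequality and the chain rule give
\[
\ep^2\Delta P\ge\big((g')^2+gg''\big)P-\ep^2|\na f|,\qquad
\ep^2\Delta g(\vp)=g(g')^2-\ep g'f+g''P^2 .
\]
Subtracting, we obtain in the weak sense
\[
\ep^2\Delta Q\ge\big((g')^2+|g''|P\big)Q-\ep|g'||f|-\ep^2|\na f| .
\]
Where $Q>0$ we have $P\ge g_+$. By \eqref{gprop}, the coefficient of $Q$ is at least $c(1+(g')^2)$ there. Let $\zeta\in C_c^\infty(B_{2s})$ equal $1$ on $B_s$, with $0\le\zeta\le1$ and $|\na\zeta|\le C/s$. We test with $\zeta^2Q_+$ and use $\na Q\cdot\na(\zeta^2Q_+)\ge-|\na\zeta|^2Q_+^2$. Young's inequality gives
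\[
\int_{B_s}Q_+^2\le C\ep^2\int_{B_{2s}}s^{-2}Q_+^2+f^2+\ep^2|\na f|^2 .
\]
Finally, $P^2+Q^2\le6\ep e$ and $\ep\Xi=\frac12(P^2-g^2)\le PQ_+$. The claim follows from the Cauchy-Schwarz inequality.
\end{proof}

\subsection{Estimation of the energy density}
\begin{lemma}\label{density}
Let $d=3$. There is $c_0\in(0,1)$, depending only on $g$ and $\beta$, with the following property. If $\overline{B_\rho}\subset\Omega$ is centred at an interface point, $\rho\le c_0$ and $\ep\le c_0\rho$, then
\[
e(B_\rho)\ge c_0\rho^2\qquad\text{or}\qquad
\Lambda^2:=\rho\int_{B_\rho}|\na w|^2+\rho^{-1}\int_{B_\rho}w^2\ge c_0 .
\]
\end{lemma}
\begin{proof}
Assume $\Lambda^2<c_0$. The Sobolev inequality gives $\norm{w}_{L^6(B_\rho)}\le C\Lambda\rho^{-1/2}$, so
\begin{equation}\label{wloc}
\norm{w}_{L^2(B_s)}+s\norm{\na w}_{L^2(B_s)}\le C\Lambda s\rho^{-1/2}\qquad\text{for }s\le\rho .
\end{equation}
If $\ep=0$, then \eqref{mono} yields $\theta'(s)\ge-C\Lambda(s\rho)^{-1/2}-C$. At a point of the reduced boundary we have $\theta(0+)\ge\gamma\pi/4$, and thus $\theta(\rho)\ge\gamma\pi/4-C(\Lambda+\rho)$. By continuity in the centre, this holds at every interface point. It proves the claim if $c_0$ is small.

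Let $\ep>0$. We first show that
\begin{equation}\label{unit}
e(B_\ep)\ge c_1\ep^2 .
\end{equation}
We may assume $e(B_\ep)\le\ep^2$. Then $\tilde\vp(y)=\vp(\ep y)$ is bounded in $H^1(B_1)$. By \eqref{weq}, \eqref{gprop} and \eqref{wloc}, $\Delta\tilde\vp$ is bounded in $L^2(B_1)$. So $\tilde\vp$ is bounded in $H^2(B_{1/2})\subset C^{1/2}(B_{1/2})$. Since $|\tilde\vp(0)|\le\frac12$, we have $|\tilde\vp|\le\frac34$ on a ball of fixed radius. This gives \eqref{unit}.

Let $M\ge2$ be fixed below, and let $c_0\le1/(4M)$. Let $\Theta$ be the maximum of $\theta$ on $[M\ep,\rho]$, attained at $s_*$. By \eqref{unit}, $\Theta\ge c_1M^{-2}$. For $M\ep\le s\le\rho/4$ we have
\[
e(B_{2s})\le16\Theta s^2,\qquad
\int_{B_{2s}}\vp^2+\ep^2|\na\vp|^2\le Cs^3+C\ep\Theta s^2 .
\]
Lemma \ref{disc} and \eqref{wloc} therefore give
\[
\int_{B_s}\Xi_+\le C(\ep\Theta)^{1/2}s\Big((\ep\Theta)^{1/2}+(\Lambda+\rho)s\rho^{-1/2}\Big).
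\]
We insert these bounds into \eqref{mono} and use $\ep\le s\le\rho$. This yields
\[
\theta'(s)\ge-C\Theta\,\ep s^{-2}-C(1+\Theta)(\Lambda+\rho)(s\rho)^{-1/2},
\]
with $C$ independent of $M$. If $s_*\le\rho/4$, integration gives
\[
\theta(\rho/4)\ge\Theta-C\Theta/M-C(1+\Theta)(\Lambda+\rho).
\]
Choose first $M$ large and then $c_0$ small, so that the right hand side is at least $\Theta/2$. Whatever the position of $s_*$, there is then $s\in[\rho/4,\rho]$ with $\theta(s)\ge\Theta/2$. Hence $e(B_\rho)\ge c_1\rho^2/(32M^2)\ge c_0\rho^2$.
\end{proof}

\subsection{Estimation of the chemical potential}\label{s4}
The next lemma expresses that a chain of small balls has logarithmically small capacity per unit length, and no less.

\begin{lemma}\label{chain}
Let $d=3$, and let $B^j=B_\rho(x_j)\subset\Omega$, $1\le j\le N$, be balls with $|x_i-x_j|\ge2\rho|i-j|$. Then
\[
\sum_j\int_{B^j}|\na w|^2+\rho^{-2}w^2\le C\log(1+N)\norm{w}_{H^1}^2 .
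\]
\end{lemma}
\begin{proof}
Let $w_j$ be the mean of $w$ on $B^j$. The balls are disjoint, so by Poincar\'e's inequality it suffices to bound $\rho\sum w_j^2$. Extend $w$ to $H^1(\R^3)$ and put $f=\sum w_j|B^j|^{-1}\mathbf 1_{B^j}$. By duality,
\[
\Big(\sum_jw_j^2\Big)^2=\Big(\int fw\Big)^2\le C\norm{w}_{H^1}^2\iint\frac{f(x)f(y)}{|x-y|}\,dx\,dy
\le C\norm{w}_{H^1}^2\sum_{i,j}\frac{|w_i||w_j|}{\rho(1+|i-j|)} .
\]
The last sum is at most $C\rho^{-1}\log(1+N)\sum w_j^2$.
\end{proof}

\begin{proposition}\label{neck}
In the setting of Theorem \ref{thm3} there are $c,c_*>0$ with the following property. Suppose that $0<a\le c_*$, $\ep\le a$, $e(A)\le a$ and $\norm{\vp-\vp_G}_{L^1}\le c_*$. If $\vp$ is not divided, then
\[
\norm{w}_{H^1}^2\ge\frac{c}{a^2|\log a|}.
\]
\end{proposition}
\begin{proof}
For small $c_*$ we have $\vp>\frac12$ on at least half of each lobe. So there is an $i$ such that no surface $S_i(s)$, $\delta<s<3\delta$, has a neighbourhood on which $\vp<-\frac12$. These surfaces are connected. If one of them contains no interface point, it follows that $\vp>\frac12$ near it. By the coarea formula, the corresponding values of $s$ have measure at most $Cc_*\le\delta/2$.

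Hence the values $s\in[\frac32\delta,\frac52\delta]$ for which $S_i(s)$ contains an interface point have measure at least $\delta/2$. Put $\rho=16a/(c_0\delta)$. Then $\ep\le c_0\rho$, and $\rho<\min(c_0,\delta/2)$ for small $c_*$. Choose a maximal $2\rho$-separated family $s_1<\dots<s_N$ of such values, and interface points $x_j\in S_i(s_j)$. We have
\[
\frac\delta{8\rho}\le N\le\frac C\rho,\qquad|x_j-x_{j'}|\ge2\rho|j-j'|,
\]
and the balls $B^j=B_\rho(x_j)$ are disjoint subsets of $A$. At most $a/(c_0\rho^2)=\delta/(16\rho)$ of them satisfy $e(B^j)\ge c_0\rho^2$. On each of the others, Lemma \ref{density} gives $\int_{B^j}|\na w|^2+\rho^{-2}w^2\ge c_0/\rho$. By Lemma \ref{chain},
\[
\frac{c_0\delta}{16\rho^2}\le C\log(1+N)\norm{w}_{H^1}^2,
\]
which is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $t\le\min(T,t_0)$ and $a=r+t^{3/7}$. By \eqref{L1} and \eqref{E4}, Proposition \ref{neck} applies at almost every time in $(0,t)$, with $Ca$ in place of $a$, provided that $r_0$ and $t_0$ are small. Since $\norm{w}_{H^1}\le CY$, we have $Y^2\ge ca^{-2}|\log a|^{-1}$ at almost every time at which $\vp$ is not divided. On the other hand, $\int_0^tY^2\le Ca$ by \eqref{E4}. Chebyshev's inequality gives the bound $Ca^3|\log a|$.

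For $t=9Cr^3|\log r|$ and small $r$ we have $r\le a\le2r$. So $Ca^3|\log a|\le8Cr^3|\log r|<t$, and the tumour is divided at some time before $t$. \qed

\section{Passing to the limit}
The remaining two theorems are proved by contradiction. In the first case we let the width of the neck tend to zero, and in the second we let the time tend to infinity.

\subsection{Proof of Theorem \ref{thm2}}
\noindent\underline{\textbf{Step 1:} Bounded dissipation.}
Estimate \eqref{E2} with $\tilde\omega=\omega_0$ gives
\begin{equation}\label{P1}
\gamma|\Sigma(t)|+cI(t)\le\gamma L_*+C(r+t).
\end{equation}
By \eqref{L1}, the tumour meets both $\{x>2l\}$ and $\{x<-2l\}$. So $\Sigma(t)$ meets each vertical line with $|x|\le2l$ at least twice.

Let $\vartheta_1(x)\in[0,1]$ be a cut-off function supported in $(-2l,2l)$ and equal to $1$ for $|x|\le\frac32l$. Put $(\xi_1,\xi_2)=(-h',1)/\sqrt{1+(h')^2}$. Let $\tilde\xi$ be a smooth field with $|\tilde\xi|\le1$ which equals the outer normal on $\pa G\cap\{|x|\ge\frac32l\}$. Writing $\bn_\Sigma=(n_1,n_2)$, the area formula and the divergence theorem give
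\begin{align*}
|\Sigma(t)|&\ge\int_{\Sigma(t)}\vartheta_1(\xi_1n_1+\xi_2|n_2|)+(1-\vartheta_1)\tilde\xi\cdot\bn_\Sigma
\ge2\int\vartheta_1\xi_2\,dx+\int_{\{\vp(t)=1\}}\zeta,\\
\zeta&:=(\vartheta_1\xi_1)'+\div\big((1-\vartheta_1)\tilde\xi\big).
\end{align*}
Both inequalities are equalities for $\pa G$ together with two copies of $J$. Hence
\[
|\Sigma(t)|\ge L_*-Cr-\tfrac12\Delta_\zeta(t).
\]
Since $h'''=O((|x|-l)^{-1/4})$ near the cusps, we have $\zeta\in W^{1,3}\cap C(\overline\Omega)$. So \eqref{time} and \eqref{P1} imply
\begin{equation}\label{P2}
I(t)\le C(r+t).
\end{equation}

\noindent\underline{\textbf{Step 2:} Convergence of the curves.}
Consider solutions with $r_j\to0$, and curves $\Sigma_j$ taken from them at times tending to $0$, outside the exceptional null sets. Parametrise $\Sigma_j$ over $\R/\mathbb Z$ with constant speed and positive orientation. By \eqref{P1}, a subsequence of the parametrisations $\mathbf c_j$ converges uniformly to a closed curve $\mathbf c$ with $|\mathbf c'|\le L_*$.

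The image of $\mathbf c$ contains $\pa G$. Otherwise $\vp_j$ would be constant on a fixed disc centred on $\pa G$, contradicting \eqref{L1}. Thus $\mathbf c$ crosses the strip $\{|x|<l\}$ twice, and its length is at least $|\pa G|+4l=L_*$. So equality holds. Then $|\mathbf c'|=L_*$ almost everywhere, the two crossings are horizontal segments, and the rest of $\mathbf c$ runs once through $\pa G$. The segments must therefore end at the cusps. The image of $\mathbf c$ is $\pa G\cup J$, a compact subset of $\Omega$. Once $T\le Cr$ is known, this proves the last assertion of the theorem.

Suppose in addition that the corresponding functions $w_j$ converge weakly in $H^1$ to some $w$. By Lemma \ref{trace}, $\norm{w_j-w}_{L^2(\Sigma_j)}\to0$. Approximating $w$ by smooth functions and using Lemma \ref{trace} again, we get $w_j\circ\mathbf c_j\to w\circ\mathbf c$ in $L^2$. The curvature of $\mathbf c_j$ is $2w_j/\gamma$. So $\mathbf c_j$ is bounded in $H^2$ and converges in $C^1$, and the curvature of $\mathbf c$ is $2w/\gamma$. The winding number of $\mathbf c$ about points of $G$ is one, so $\pa G$ is traversed positively. We conclude that $w$ belongs to the zero set of
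\[
\mathcal N(w):=\sum_\pm\Big\|2w(\cdot,\pm h(\cdot))+\frac{\gamma h''}{(1+(h')^2)^{3/2}}\Big\|_{L^2(-2l,2l)} .
\]
This functional is convex and weakly sequentially continuous on $H^1$, and $\mathcal N(w)\le C(1+\norm{w}_{H^1})$.

\medskip\noindent\underline{\textbf{Step 3:} Averaging in time.}
If the bound $T\le Cr$ is false, there are solutions with $r_j\le j^{-2}$ which exist up to $t_j=jr_j$. Note that $t_j\to0$ and $r_j/t_j\to0$. By \eqref{P2}, the averages of $w_j,\mu_j,\omega_j,\bv_j$ over $(0,t_j)$ are bounded in $H^1$, and those of $\Gamma_\vp$ are bounded in $L^6$. We pass to weak limits, denoted by a bar. By \eqref{time}, $\bar\omega$ is a limit of the initial values of $\omega_j$, so it is Lipschitz. Hence $\bar w-\bar\mu$ is Lipschitz.

Fix $M\ge1$. By Step 2, $\mathcal N(w_j(t))\to0$ uniformly over almost all $t<t_j$ with $Y_j(t)\le M$. The other times contribute at most $CI_j(t_j)/(Mt_j)\le C/M$ to the average of $\mathcal N(w_j)$. By convexity, $\mathcal N(\bar w)=0$.

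Now take $0\le\zeta\in C_c^\infty(\Omega\setminus\overline G)$. Its support may cross $J$. Since $\vp_j\ge-1$,
\[
\frac1{t_j}\intO(\vp_j(t_j)-\vp_j(0))\zeta\ge-C\frac{r_j}{t_j}\longrightarrow0 .
\]
We average \eqref{weakphi} over $(0,t_j)$ and use \eqref{L1}. This gives
\[
m(-1)\Delta\bar\mu\ge-\bar\Gamma_\vp-\div\bar\bv\qquad\text{in }\Omega\setminus\overline G .
\]
The right hand side is in $L^6$, because $\div\bv_j=\Gamma_\bv$ is bounded. Its Newtonian potential is therefore Lipschitz on $\Omega$. So there is $U\in H^1$, subharmonic in $\Omega\setminus\overline G$, such that $U-\bar w$ is Lipschitz and vanishes at the cusp $(l,0)$.

\medskip\noindent\underline{\textbf{Step 4:} A barrier at the cusp.}
Let $(\rho,\alpha)$ be polar coordinates centred at $(l,0)$, and let $\rho_0$ be small. Since $\mathcal N(\bar w)=0$, the traces of $U$ satisfy
\begin{equation}\label{tr}
|U|\le C\rho\ \text{ on }J,\qquad U\le-c\rho^{3/4}+C\rho\ \text{ on }\pa G,\qquad\text{for }\rho<2\rho_0 .
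\end{equation}
For large $M$, the function $(U-M)_+$ on $\{y>h(x)\}$, extended by zero, is subharmonic in $\{\rho<2\rho_0\}$. Hence $U$ is bounded above on $D=\{\rho<\rho_0,\ y>h(x)\}$. With $c$ from \eqref{tr}, put
\[
\Pi=-c\rho^{3/4}\sin\big(\tfrac34(\pi-\alpha)\big)+C_1\rho^{7/8}\cos\big(\tfrac78(\alpha-\tfrac\pi2)\big),\qquad0\le\alpha\le\pi .
\]
This function is harmonic and belongs to $H^1(D)$, and the cosine is at least $\cos(7\pi/16)>0$. For large $C_1$ we have $U\le\Pi$ on $\pa D$, and therefore in $D$. The reflected bound holds below the axis.

It follows that the mean of $U$ over the disc with centre $(l-s,0)$ and radius $s/2$ is at most $-c's^{3/4}+Cs^{7/8}$, where $c'>0$. But $U$ is subharmonic in this disc. For a.e.\ $s$, its mean is thus at least its trace at the centre, which is at least $-Cs$ by \eqref{tr}. This is a contradiction for small $s$. \qed

\subsection{Proof of Theorem \ref{thmP}}
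\noindent\underline{\textbf{Step 1:} The generating curve.}
Here $w=\mu$, the volume $V$ is conserved, and $\gamma|\Sigma(t)|+\int_0^t\mathcal D\le\gamma|\Sigma(0)|$. The interface remains a smooth torus of revolution, so it does not meet the axis. Parametrise its generating curve by arclength as $(z(s),h(s))$, with $(z',h')=(\cos\alpha,\sin\alpha)$. By continuity in time, $e^{i\alpha}$ has winding number zero over one period.

The tumour contains the cylinder of radius $\min h$, so $\pi\min h^2\le V/L$. Also $\pi(\max h^2-\min h^2)\le2\pi\int h\,ds=|\Sigma(t)|$. Hence $\pi\max h^2\le V/L+|\Sigma(0)|<\pi R^2$, and the interface stays away from $\pa\Omega$.

We have $\kappa=\cos\alpha/h-\alpha'$. Therefore $Z=he^{i\alpha}$ satisfies
\begin{equation}\label{Z}
Z'=i-i\kappa Z,\qquad|\Sigma|=2\pi\int|Z|\,ds,\qquad
L=\int\frac{\operatorname{Re}Z}{|Z|}\,ds,\qquad V=\pi\int|Z|\operatorname{Re}Z\,ds,
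\end{equation}
with integrals over one period. The differential equation has no singularity on the axis.

\medskip\noindent\underline{\textbf{Step 2:} The limit $t\to\infty$.}
Suppose that the solution is global. Then there are times $t_j$ with $\norm{\na\mu(t_j)}_{L^2}\to0$. Use \eqref{FV0} with $X=(x',0)$, cut off near $\pa\Omega$. Since $\intO\vp\div X=4V$, the mean values of $\mu(t_j)$ are bounded. Along a subsequence, $2\mu(t_j)/\gamma$ thus converges in $H^1$ to a constant $\bar\kappa$. Lemma \ref{trace}, whose proof is local, gives
\[
\int|\kappa_j-\bar\kappa|\,|Z_j|\,ds=\frac1{2\pi}\norm{\kappa_j-\bar\kappa}_{L^1(\Sigma(t_j))}\longrightarrow0 .
\]
Integrating the equation for $Z_j$ over a period shows that its length satisfies $L\le\ell_j\le\int|\kappa_j||Z_j|\,ds\le C$. Along a further subsequence, $\ell_j\to\ell$ and $Z_j(0)$ converges. By variation of constants, $Z_j$ converges locally uniformly to an $\ell$-periodic solution of $Z'=i-i\bar\kappa Z$. Periodicity forces $\bar\kappa\ne0$, and
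\[
Z(s)=\bar\kappa^{-1}\big(1+qe^{-i\bar\kappa(s-s_0)}\big),\qquad q\ge0,
\]
where $q=0$ or $\bar\kappa\ell\in2\pi\mathbb Z$. If $q>1$, then $Z$ winds around the origin, and so does $Z_j$ for large $j$. This is impossible, so $q\le1$. As $Z$ has at most finitely many zeros in a period, we can pass to the limit in the three integrals in \eqref{Z}. The formula for $L$ shows that $\bar\kappa>0$.

\medskip\noindent\underline{\textbf{Step 3:} Comparison with the cylinder.}
For $q<1$ the binomial series gives
\[
\mathcal M(p_1,p_2):=\frac1{2\pi}\int_0^{2\pi}(1+qe^{i\tau})^{p_1}(1+qe^{-i\tau})^{p_2}\,d\tau=\sum_{k\ge0}\binom{p_1}k\binom{p_2}kq^{2k}.
\]
For $(p_1,p_2)=(\frac12,\frac12)$ all terms are nonnegative. For $(\frac12,-\frac12)$ and $(\frac32,\frac12)$ all terms with $k\ge2$ are nonpositive. Hence
\[
\mathcal M(\tfrac12,\tfrac12)\ge1+\tfrac14q^2,\qquad
\mathcal M(\tfrac12,-\tfrac12)\le1-\tfrac14q^2,\qquad
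\mathcal M(\tfrac32,\tfrac12)\le1+\tfrac34q^2 .
\]
These bounds extend to $q=1$ by dominated convergence. By \eqref{Z}, the three quantities are equal to $\bar\kappa\lim|\Sigma(t_j)|/(2\pi\ell)$, $L/\ell$ and $\bar\kappa^2V/(\pi\ell)$. Since
\[
(1-\tfrac14q^2)(1+\tfrac34q^2)\le(1+\tfrac14q^2)^2,
\]
we obtain $4\pi VL\le\lim|\Sigma(t_j)|^2\le|\Sigma(0)|^2$. This contradicts \eqref{plateau}. \qed

\end{document}
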